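\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.7cm]{geometry}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title{A strong mean field limit for the\\ Hamiltonian Vlasov system with singular forces}
\author{Claude}
\date{Autonomous unpublished manuscript}

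\begin{document}
\maketitle

\begin{abstract}
\noindent
Neiss and Pickl derived the Hamiltonian Vlasov equation, which governs a complex square root of the phase space density, from Newtonian dynamics with a regular potential. We extend their theorem to forces with a singularity $|x|^{-a}$, without cutoff, noise, or any assumption on the $N$ particle solution. We allow $a<2-1/\sqrt2$ in two dimensions, which includes the Coulomb force, $a<9-\sqrt{51}\approx1.86$ in three dimensions, and $a<(d+1)/2$ in dimensions $d\geq6$. In every dimension $d\ge2$ the range exceeds the one known for the classical mean field limit of deterministic particles. As a consequence, marginals of any order $k=o(N)$ converge in total variation, at a rate which is a power of $k/N$. For regular potentials we improve the rate of Neiss and Pickl from $N^{-1/5}$ to $N^{-1}$.
\end{abstract}

\section{Introduction}

The Vlasov equation is expected to describe a large number $N$ of weakly coupled Newtonian particles. This is classical for Lipschitz forces \cite{BH,Dob} and also known for bounded ones \cite{JW}. Forces with a singularity $|x|^{-a}$ are much harder. The Coulomb force corresponds to $a=d-1$, and in three dimensions it has been treated only with a cutoff \cite{LP,FP}. Without cutoff, Hauray and Jabin \cite{HJ} reached $a<1$, and Bresch, Duerinckx and Jabin \cite{BDJ} reached all locally square integrable forces, hence $a<d/2$. The best deterministic result we know of is due to Duerinckx and Jabin \cite{DJ}. It gives narrow convergence of the marginals, without a rate, for
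\[
a<\tfrac d2+\tfrac1{16}\Big(5d+4-\sqrt{(5d+4)^2-32d}\Big),
\]
which includes the planar Coulomb force. Nam and Nguyen \cite{NN} obtain weak convergence for all $a<(d+1)/2$ after adding a vanishing noise, and they list the removal of the noise and quantitative estimates as open problems. Rates in total variation are available under stronger assumptions on the force, all of which imply local square integrability; see \cite{JW,KJ} and \cite[Rem.~1.2]{BDJ}.

\medskip\noindent
A stronger notion of convergence comes from the Hamiltonian formulation of \cite{FKS,Neiss}, in which the density is written as $f=|\alpha|^2$. Neiss and Pickl \cite{NP} regard the square root $\alpha_N$ of the $N$ particle density as a bosonic wave function. Following \cite{Pickl}, they count the number $\cN$ of particles outside the state $\alpha$. For $C^3$ potentials and factorized data, their Theorem~4.8 bounds the expectation $\beta_N^\lambda$ of $\min\{\cN/N^\lambda,1\}$ by $C(N^{-\lambda}+N^{-(1-\lambda)/4})$. The share of particles outside $\alpha$ is therefore $O(N^{-1/5})$. They remark that square integrable forces could be admitted if second derivatives of $\alpha_N$ were known to be bounded uniformly in $N$.

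\medskip\noindent
We prove that $\beta_N^\lambda\le CN^{-\gamma\lambda}$ for all $\lambda\in[0,1]$ and some $\gamma>0$, with no hypothesis on $\alpha_N(t)$, whenever $a$ lies below the threshold $a_d$ in the following table. The force may be attractive or repulsive, and the estimate holds as long as the mean field solution stays regular.
\begin{center}
\begin{tabular}{l|ccccc}
$d$ & $2$ & $3$ & $4$ & $5$ & $\geq6$\\\hline
threshold in \cite{DJ} & $1.16$ & $1.67$ & $2.18$ & $2.68$ & below $d/2+1/5$\\
$a_d$ & $1.29$ & $1.86$ & $2.41$ & $2.96$ & $(d+1)/2$
\end{tabular}
\end{center}
It follows that the $k$-th marginal is within $C(k/N)^{\gamma/2}$ of $f^{\otimes k}$ in total variation. To our knowledge, neither a rate nor strong convergence had been proved for planar Coulomb particles. On the other hand, \cite{DJ} admits rough kernels and correlated data and identifies the fluctuations, whereas we assume a pointwise bound on the gradient of the force and factorized data. For regular potentials we show $\beta_N^\lambda\le CN^{-\lambda}$, so that the share of particles outside $\alpha$ is $O(N^{-1})$.

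\medskip\noindent
For singular forces we follow the ratio $\alpha_N/\alpha^{\otimes N}$ along the Newtonian trajectories. Its logarithm is the time integral of a centered sum over pairs, the one which also drives the relative entropy in \cite{JW}. As long as the ratio is bounded, Liouville's theorem reduces every estimate to one for independent particles. On each dyadic distance scale we write the pair sum as a time derivative plus a small error, and this keeps the ratio bounded. The gain comes from integrating the force along mean field characteristics over a scale dependent time window. That time integration tames the singularity is also the basis of \cite{HJ,FP,DJ,NN}. Likelihood ratios expressed through pair sums are familiar from diffusions \cite{Szn}, and our last step is a classical counterpart of the norm approximation for bosons \cite{LNS}.

\medskip\noindent
Section~\ref{sec:eq} sets up the equations and relates them. Section~\ref{sec:wp} shows that, with high probability, the singular dynamics exists and the ratio stays bounded. Section~\ref{sec:mf} contains the mean field limits.

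For $d\le5$ we fall short of the full range $a<(d+1)/2$, and the Coulomb force in three dimensions remains open. Proposition~\ref{prop:sharp} shows that the bound on the ratio is false at $a=(d+1)/2$. For that bound, our range is thus optimal when $d\ge6$.

\section{The equations}\label{sec:eq}

Let $d\geq2$, $N\geq3$, $z=(x,v)\in\R^{2d}$ and $\langle z\rangle=(1+|z|^2)^{1/2}$. The potential $\Gamma\in C^2(\R^d\setminus\{0\})$ is even, and the force $K=-\nabla\Gamma$ satisfies, for some $0<a<d$,
\begin{equation}\label{Pot}\tag{Pot$_a$}
|K(x)|+\min\{1,|x|\}\,|\nabla K(x)|\le C_\Gamma\,(1+|x|^{-a}).
\end{equation}
The thresholds are
\[
a_2=2-\frac1{\sqrt2},\qquad a_d=3d-\sqrt{6d^2-d}\quad(3\le d\le5),\qquad a_d=\frac{d+1}2\quad(d\ge6).
\]

\subsection{The dynamical systems}

\subsubsection{Particle system}

The particles $Z=(z_1,\dots,z_N)$ move according to
\begin{equation}\label{New}\tag{New}
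\dot x_i=v_i,\qquad \dot v_i=\frac1{N-1}\sum_{j\ne i}K(x_i-x_j).
\end{equation}
Solutions are understood to be free of collisions. They are unique, and the flow preserves Lebesgue measure where it is defined. The derivative along solutions is
\[
\cL=\partial_t+\sum_iv_i\cdot\nabla_{x_i}+\frac1{N-1}\sum_{i\ne j}K(x_i-x_j)\cdot\nabla_{v_i}.
\]
We solve the Hamiltonian Liouville equation $\cL\alpha_N=0$ by transport. That is, $\alpha_N(t,Z_t)=\alpha_N(0,Z_0)$ for every solution of \eqref{New} on $[0,t]$, and $\alpha_N(t)=0$ at the points not reached in this way. Mass could be lost through collisions or blow-up, and bounding this loss is part of the result. Except in Theorem~\ref{thm:reg}, the initial datum is $\alpha_N(0)=\alpha(0)^{\otimes N}$.

\subsubsection{Hamiltonian Vlasov system}

For $\alpha$ normalized in $L^2(\R^{2d})$ put
\[
f=|\alpha|^2,\qquad E=K*\int f\dd v,\qquad J=\int\bar\alpha\,\nabla_v\alpha\dd v,\qquad \cD=\partial_t+v\cdot\nabla_x+E\cdot\nabla_v .
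\]
After an integration by parts, the Hamiltonian Vlasov equation of \cite{NP} reads
\begin{equation}\label{HVl}\tag{HVl}
\cD\alpha=(K*J)\,\alpha ,
\end{equation}
where the convolution includes a scalar product. Since $J$ is purely imaginary, $f$ solves the Vlasov equation $\cD f=0$.

For singular forces we consider a classical solution on $[0,T]$ which has no zeros, has continuous second derivatives in $z$, and satisfies
\begin{equation}\label{Reg}\tag{Reg}
|\alpha|^2\le C_0e^{-|z|/C_0},\qquad |\nabla_z\alpha|+|\nabla_z^2\alpha|\le C_0\langle z\rangle^{C_0}|\alpha| .
\end{equation}
As $K\in L^1+L^\infty$, the fields $E$ and $\nabla E$ are then bounded. The mean field flow $\varphi_{s,t}$, from time $t$ to time $s$, is $C^1$, preserves Lebesgue measure, transports $f$, and changes $\langle z\rangle$ by a bounded factor.

\begin{rmk}
Let $\alpha(0)=e^\ell$, where $\ell\in C^3$ has polynomially bounded derivatives and $\operatorname{Re}\ell\le C-|z|/C$. Gaussians are an example. The usual iteration along characteristics gives a solution with \eqref{Reg} on some time interval, and it can be continued as long as $\nabla E$ stays bounded. For the planar Coulomb force this is the case for all times \cite{UO}. Our proofs use only \eqref{Reg}.
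\end{rmk}

\subsection{Relation between the two systems}

Constants $C,c>0$ depend only on $d,a,T,C_\Gamma,C_0$, and all estimates are uniform in $t\in[0,T]$. The letter $\omega$ stands for a weight $C\langle z_1\rangle^C\langle z_2\rangle^C$, without the last factor if $z_2$ has been integrated out. It may change from line to line.

Let $P_t=f(t)^{\otimes N}$. We write $\E_t$, or just $\E$, for the expectation under $P_t$, and $\|\cdot\|_p$ for the norm of $L^p(P_t)$. The average over $z_i$ alone is $\E^i$. For a function $H$ of $k$ particles, $\Pi H=\prod_{i\le k}(1-\E^i)H$ is its centered version. For a kernel $g(t,z_1,z_2)$ put
\[
U[g]=\frac1{N-1}\sum_{i\ne j}(\Pi g)(z_i,z_j).
\]
The operators $\cD$ and $\varphi_{s,t}$ act on kernels by moving both particles. Since the flow transports $f$, they commute with $\Pi$. Finally let
\[
\sigma=\frac{\nabla_v\alpha}{\alpha},\qquad \phi(z_1,z_2)=\tfrac12K(x_1-x_2)\cdot\big(\sigma(z_1)-\sigma(z_2)\big),
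\]
and define, along a solution of \eqref{New},
\[
W_t=\int_0^tU[\phi](s,Z_s)\dd s .
\]

\begin{lem}[Transport formula]\label{lem:transport}
There is a real number $\vartheta_N(t)$ such that every solution of \eqref{New} on $[0,t]$ satisfies
\begin{equation}\label{eq:ratio}
\alpha_N(t,Z_t)=e^{i\vartheta_N(t)-W_t}\,\alpha(t)^{\otimes N}(Z_t).
\end{equation}
If $\cG$ is a set of initial points whose solutions exist on $[0,t]$ and have $|W_t|\le h$, then
\begin{equation}\label{eq:liouville}
\int_\cG\cE(Z_t)\dd P_0\le e^{2h}\,\E_t\cE\qquad\text{for all measurable }\cE\ge0 .
\end{equation}
\end{lem}

\begin{proof}
As $K$ is odd, $U[\phi]=U[\phi']$ with $\phi'=K(x_1-x_2)\cdot\sigma(z_1)$. We have $\E^2\phi'=E(x_1)\cdot\sigma(z_1)$ and $\E^1\phi'=-(K*J)(x_2)$. Hence \eqref{HVl} gives
\[
\cL\alpha^{\otimes N}=\Big(U[\phi]-N\int E\cdot J\dd x\Big)\alpha^{\otimes N}.
\]
The last integral is imaginary, so \eqref{eq:ratio} follows by integration along the solution. In particular $P_0(Z_0)=e^{-2\operatorname{Re}W_t}P_t(Z_t)$. The change of variables $Z_0\mapsto Z_t$ gives \eqref{eq:liouville}.
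\end{proof}

\section{Well-posedness and density bounds for singular potentials}\label{sec:wp}

In this section \eqref{Pot} and \eqref{Reg} are in force.

\subsection{Sums over pairs}

We say that a symmetric kernel $g$ has \emph{size} $(A,B)$ if $|g|\le A\omega$ and $\E^2|g|^2\le B^2\omega$.

\begin{lem}\label{lem:U}
\begin{enumerate}[label=(\roman*)]
\item Let $1\le p\le2$ and $k\le3$. With the sum taken over distinct indices,
\[
\Big\|\sum(\Pi H)(z_{i_1},\dots,z_{i_k})\Big\|_p\le CN^{k/p}\|H\|_p .
\]
For $k=2$ also $\big\|\sum_{i\ne j}(H(z_i,z_j)-\E H)\big\|_p\le CN^{1+1/p}\|H\|_p$.
\item If $g$ has size $(A,B)$ and $2\le m\le\log N$, then
\[
\|U[g]\|_m\le C\big(mB+N^{-1}(\log N)^CA\big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
\textbf{(i)} Use the triangle inequality for $p=1$, orthogonality for $p=2$, and the Riesz--Thorin theorem in between.

\textbf{(ii)} We combine decoupling \cite[Thm.~3.1.1]{dlPG} with the moment inequality of Gin\'e, Lata{\l}a and Zinn \cite[Thm.~3.2]{GLZ}, bounding the operator norm there by the Hilbert--Schmidt norm. For a symmetric centered kernel $\bar g$ and $m\ge2$ this gives, with a universal constant,
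\begin{multline*}
\Big\|\sum_{i\ne j}\bar g(z_i,z_j)\Big\|_m\le C\Big(mN\|\bar g\|_2+m^{3/2}N^{1/2}\Big\|\max_i\big(\E^2|\bar g|^2\big)^{1/2}(z_i)\Big\|_m\\
+m^2\Big\|\max_{i,j}|\bar g(z_i,z_j')|\Big\|_m\Big),
\end{multline*}
where the $z_j'$ are independent copies. The kernel $\bar g=\Pi g$ has size $(CA,CB)$. By the exponential decay of $f$, the maximum of $2N$ weights $\langle z_i\rangle^C$ has $L^m$ norm at most $C(\log N)^C$. The claim follows.
\end{proof}

\noindent The collective response of the particles is described by the operator
\[
\cK=\frac{N-2}{N-1}(\cK_1+\cK_2),\qquad
\cK_1g(z_1,z_2)=-\int K(x_*-x_1)\cdot\nabla_vf(z_*)\,g(z_*,z_2)\dd z_* ,
\]
where $\cK_2$ acts in the same way on the second variable.

\begin{lem}[Derivative of a pair sum]\label{lem:gen}
The operator $\cK$ is bounded on $L^2(f^{\otimes2})$, and it maps kernels of size $(A,B)$ to kernels of size $(CA,CB)$.

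Let $g$ be a symmetric $C^1$ kernel, polynomially bounded together with its first derivatives, with $|\nabla_{v_1}g|\le A'\omega$. Put $I[g]=\E\big[(1+|x_1-x_2|^{-a})|\nabla_{v_1}g|\big]$. Then
\begin{equation}\label{eq:gen}
\cL U[g]=U[\cD g+\cK g]+c[g]+R[g],
\end{equation}
where $c[g]$ depends only on time and $|c[g]|\le CI[g]$. For fixed $p\in(1,2]$ with $p<d/a$,
\begin{equation}\label{eq:R}
\|R[g]\|_1\le CN^{3/p-2}\|\nabla_{v_1}g\|_p+C\min\big\{I[g],\,N^{1/p-1}A'\big\}.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{Reg}, the integral $\int|K(x_*-x)|\langle z_*\rangle^Cf(z_*)\dd z_*$ is bounded uniformly in $x$, and $|\nabla_vf|\le C\langle z\rangle^Cf$. This gives the pointwise bound on $\cK_1g$, and Minkowski's inequality gives the bound on $\E^2|\cK_1g|^2$. By Cauchy--Schwarz,
\[
|\cK_1g(z_1,z_2)|^2\le C\int|K(x_*-x_1)|\,|g(z_*,z_2)|^2f(z_*)\dd z_* ,
\]
so $\E^1|\cK_1g|^2\le C\,\E^1|g|^2$. The statements on $\cK$ follow.

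Let $\widetilde K_{ik}=K(x_i-x_k)-E(x_i)$ and $H(z_1,z_2,z_3)=\widetilde K_{13}\cdot\nabla_{v_1}\Pi g(z_1,z_2)$. Then
\[
\cL U[g]=U[\cD g]+\frac2{(N-1)^2}\Big(\sum_{i,j,k\text{ distinct}}H(z_i,z_j,z_k)+\sum_{i\ne j}H(z_i,z_j,z_j)\Big).
\]
The kernel $H$ is centered in $z_2$ and $z_3$. An integration by parts in $v_1$ shows $\E^1H=(\Pi\cK_1g)(z_3,z_2)$. The triple sum therefore contributes
\[
U[\cK g]+R_3,\qquad R_3=\frac2{(N-1)^2}\sum_{i,j,k\text{ distinct}}(\Pi H)(z_i,z_j,z_k).
\]
Since $\E^3|\widetilde K_{13}|^p\le C$, Lemma~\ref{lem:U}(i) bounds $\|R_3\|_p$ by the first term of \eqref{eq:R}.

With $H_2(z_1,z_2)=H(z_1,z_2,z_2)$, the double sum contributes its mean $c[g]=\frac{2N}{N-1}\E H_2$ and a remainder $R_2$. We have $\|H_2\|_1\le CI[g]$ and $\|H_2\|_p\le CA'$. Lemma~\ref{lem:U}(i), with exponents $1$ and $p$, bounds $\|R_2\|_1$ by the second term of \eqref{eq:R}.
\end{proof}

\subsection{Close encounters}

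Assume now $a<a_d$. Increasing $a$ only weakens \eqref{Pot}, so we may suppose $a>d/2$. Then $a>1$ and $\kappa=d+1-2a\in(0,1)$. The definition of $a_d$ enters through the inequalities
\begin{equation}\label{eq:cond}
3a<2d,\qquad a^2-6da+3d^2+d>0,\qquad \kappa>(1-\mu)(1-\kappa),
\end{equation}
the last for a suitable $\mu\in(0,1)$ with $\mu\le a-1$. The first is immediate. The second says $a<3d-\sqrt{6d^2-d}$, and this number is at least $a_d$ for all $d\ge2$. For the third, take $\mu$ close to $1$ if $a\ge2$, and $\mu=a-1$ otherwise. In the latter case the inequality is automatic for $d=3$, and for $d=2$ it reads $2a^2-8a+7>0$.

Fix a smooth radial $\chi:\R^d\to[0,1]$ with $\chi=1$ for $|x|\le1/2$ and $\chi=0$ for $|x|\ge1$. For dyadic numbers $r,b\le1$ let
\[
\phi^{<r}=\chi\Big(\frac{x_1-x_2}r\Big)\phi,\qquad \phi^{>r}=\phi-\phi^{<r},\qquad \phi_b=\phi^{<b}-\phi^{<b/2}.
\]
Given a small $\eta>0$, put $\eta'=\eta/(2d)$ and attach to the scale $b$ a time and a velocity,
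\[
\tau=b^{\kappa-4\eta}\ge b,\qquad w=\big(N^{1+\eta'}b^{d-a}\big)^{-1/d}.
\]
We call $b$ \emph{resolved} if $w\le1$. There are $O(\log N)$ resolved scales.

\begin{lem}[Corrector at one scale]\label{lem:corr}
There are $\eta,\delta,b_0>0$ with the following property. For every resolved $b\le b_0$ one can write
\[
U[\phi_b]=\cL X_b+Y_b+R_b ,
\]
where $X_b$ is $C^1$ and vanishes at $t=0$, and, for $2\le m\le\log N$,
\[
\|X_b\|_m+\|Y_b\|_m\le Cmb^{2\eta},\qquad \|R_b\|_1\le CN^{-\delta}.
\]
\end{lem}

\begin{proof}
\textbf{(i) Construction.} We first discard slow encounters. Put
\[
\phi_b^*=\Big(1-\chi\Big(\frac{v_1-v_2}w\Big)\Big)\phi_b\quad\text{if }w>b/\tau,\qquad \phi_b^*=\phi_b\quad\text{otherwise.}
\]
By Lemma~\ref{lem:U}(i),
\begin{equation}\label{eq:slow}
\|U[\phi_b-\phi_b^*]\|_1\le CNb^{d-a}w^d=CN^{-\eta'}.
\end{equation}
With the window $\mathcal I=[\max\{0,t-\tau\},t]$, define
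\[
g(t)=\int_{\mathcal I}\Big(1-\frac{t-s}\tau\Big)\phi_b^*(s)\circ\varphi_{s,t}\dd s,\qquad
g'(t)=\frac1\tau\int_{\mathcal I}\phi_b^*(s)\circ\varphi_{s,t}\dd s .
\]
Then $\cD g=\phi_b^*-g'$. By \eqref{eq:gen}, the decomposition holds with
\[
X_b=U[g],\qquad Y_b=U[g'-\cK g]-c[g],\qquad R_b=U[\phi_b-\phi_b^*]-R[g].
\]

\noindent\textbf{(ii) Duration of an encounter.} Let $y(s)$ and $u(s)$ be the relative position and velocity of $\varphi_{s,t}z_1$ and $\varphi_{s,t}z_2$. Then $|\dot u|\le L|y|$ with $L=\sup|\nabla E|$. Choose $b_0$ so small that $\tau\le1$ and $L\tau\le1/8$. Between two times $s,s'\in\mathcal I$ we then have $|y|\le2(|y(s)|+|s'-s||u(s)|)$, and so
\begin{equation}\label{eq:straight}
\begin{aligned}
|y(s')-y(s)-(s'-s)u(s)|&\le L|s'-s|^2\big(|y(s)|+|s'-s||u(s)|\big),\\
|u(s')-u(s)|&\le\tfrac14\big(|y(s)|+|u(s)|\big).
\end{aligned}
\end{equation}
Put $\nu=|u|+b/\tau$. If $|y(s)|\le b$, it follows that for all $s'\in\mathcal I$
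\begin{equation}\label{eq:geo}
\tfrac12\nu(s)\le\nu(s')\le2\nu(s),\qquad |s'-s|\,\nu(s)\le C\big(|y(s')|+b\big).
\end{equation}
Let $S\subset\mathcal I$ be the set of times at which the pair lies in the support of $\phi_b^*$, and let $\Theta$ be its measure. On $S$ we have $|y|\le b$ and $\nu\ge w/2$. Hence \eqref{eq:geo} gives
\begin{equation}\label{eq:theta}
\Theta\le Cb/w,\qquad \Theta\le Cb/\nu(s)\quad\text{for all }s\in\mathcal I .
\end{equation}
Changing variables along the flow and using \eqref{Reg}, we find
\begin{equation}\label{eq:ball}
\E^2\big[\omega\,\one_{|y(s)|\le b}\,|u(s)|^{-\theta}\big]\le\omega\,b^d\qquad\text{for fixed }0\le\theta<2 .
\end{equation}
Since $\Theta^p\le\int_S(Cb/|u(s)|)^{p-1}\dd s$, this implies
\begin{equation}\label{eq:thetap}
\E^2[\omega\,\Theta^p]\le\omega\,\tau\,b^{d+p-1}\qquad(1\le p\le2).
\end{equation}

\noindent\textbf{(iii) Size of the kernels.} Both $|g|$ and $|g'|$ are at most $\omega\,b^{-a}\Theta/\tau$. By \eqref{eq:theta} and \eqref{eq:thetap} they have size $(A,B)$ with
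\[
B^2=\frac{b^\kappa}\tau=b^{4\eta},\qquad
\frac AN=\frac{b^{1-a}}{N\tau w}=N^{\eta'}b^{4\eta}w^{d-1}\le N^{-\eta'}b^{3\eta}.
\]
In the last step we used $w^{d-1}\le w^\eta\le(Nb^d)^{-\eta/d}$. Lemmas~\ref{lem:U}(ii) and \ref{lem:gen} now bound $\|U[g]\|_m$ and $\|U[g'-\cK g]\|_m$ by $Cmb^{2\eta}$.

\medskip
\noindent\textbf{(iv) Velocity gradient.} The $v_1$-derivative of the position component of $\varphi_{s,t}z_1$ is $O(t-s)$, and that of the velocity component is $O(1)$. The gradient of the velocity cutoff is $O(1/\nu)$. By \eqref{eq:geo}, and because $b/\tau\le\nu\le|u|+1$,
\begin{equation}\label{eq:grad}
|\nabla_{v_1}g|\le\omega\,b^{-a}\int_S\Big(\frac{t-s}b+1+\frac1{\nu(s)}\Big)\dd s
\le\omega\,b^{-a-1}\,\Theta\,\min\Big\{\tau,\frac{|y(t)|+b}{\nu(t)}\Big\}.
\end{equation}
Thus we may take $A'=b^{-a-1}$, and \eqref{eq:thetap} gives
\begin{equation}\label{eq:gradp}
\|\nabla_{v_1}g\|_p\le C\tau\,b^{-a}(\tau b^{d-1})^{1/p}.
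\end{equation}
To estimate $I[g]$, note that $1+|y(t)|^{-a}\le\omega|y(t)|^{-a}$. On $\{|y(t)|\le b\}$, \eqref{eq:theta} and \eqref{eq:grad} give
\[
|\nabla_{v_1}g|\le\omega\,b^{1-a}\nu(t)^{-2}\le\omega\,b^{1-a}(\tau/b)^{1-\mu}|u(t)|^{-1-\mu}.
\]
This region contributes at most $Cb^\kappa(\tau/b)^{1-\mu}$ to $I[g]$. On $\{|y(t)|>b\}$, for $s\in S$, \eqref{eq:geo} and $\mu\le a-1$ give
\[
|y(t)|^{-a}\,\frac{|y(t)|+b}{\nu(t)}\le Cb^{1-a+\mu}(t-s)^{-\mu}|u(s)|^{-1-\mu}.
\]
By \eqref{eq:grad} and \eqref{eq:ball}, this region contributes at most $Cb^{d-2a+\mu}\tau^{1-\mu}$, which is the same bound. The third inequality in \eqref{eq:cond} shows, for small $\eta$, that
\[
|c[g]|\le CI[g]\le Cb^{\kappa-(1-\mu)(1-\kappa+4\eta)}\le Cb^{2\eta}.
\]
This completes the estimate of $Y_b$.

\medskip
\noindent\textbf{(v) Remainder.} By \eqref{eq:R} and \eqref{eq:gradp},
\[
\|R[g]\|_1\le CN^{3/p-2}\,\tau^{1+1/p}\,b^{(d-1)/p-a}+C\min\big\{b^{2\eta},\,N^{1/p-1}b^{-a-1}\big\}.
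\]
The minimum is bounded by a negative power of $N$, uniformly in $b$. Write $b=N^{-\xi}$, so that $0\le\xi\le(1+\eta')/(d-a)$. The first term is a power of $N$ whose exponent is affine in $\xi$. For $\eta=0$ and $p=d/a$, its values at the two endpoints are
\[
\frac{3a}d-2\qquad\text{and}\qquad-\frac{a^2-6da+3d^2+d}{d(d-a)}.
\]
Both are negative by \eqref{eq:cond}. They remain negative if $p$ is slightly below $d/a$ and $\eta$ is small. Together with \eqref{eq:slow}, this proves the bound on $R_b$.
\end{proof}

\noindent Summing over the scales gives a bound that holds along every single trajectory.

\begin{prop}[Short range part]\label{prop:short}
There is $\eps\in(0,1/2)$ with the following property. For dyadic $r\le\eps$ and $1/\eps\le m\le\log N$ there is a function $\cE(s,Z)\ge0$ with $\E_s\cE\le C(N^{-\eps}+r^{\eps m})$ such that every solution of \eqref{New} on $[0,t]$ satisfies
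\[
\Big|\int_0^tU[\phi^{<r}](s,Z_s)\dd s\Big|\le Cmr^\eps+\int_0^t\cE(s,Z_s)\dd s .
\]
\end{prop}

\begin{proof}
The unresolved scales below $r$ add up to a kernel $\phi^{<b}$ with $Nb^{d-a}\le N^{-\eta'}$. Hence $\|U[\phi^{<b}]\|_1\le CN^{-\eta'}$, and we include $|U[\phi^{<b}]|$ in $\cE$.

Let $b\le r$ be resolved. Put $\ell_b=Cmb^\eta$, with the constant from Lemma~\ref{lem:corr}, and let $B_b$ be the set where $|X_b|>\ell_b$ or $|Y_b|>\ell_b$. By Markov's inequality, $P_s(B_b)\le2b^{\eta m}$. Since $X_b$ vanishes initially,
\[
|X_b(t,Z_t)|\le\ell_b+\int_0^t\one_{B_b}\,|\cL X_b|\dd s,\qquad |\cL X_b|\le|U[\phi_b]|+|Y_b|+|R_b| .
\]
Therefore
\[
\Big|\int_0^tU[\phi_b]\dd s\Big|\le(1+T)\ell_b+\int_0^t\cE_b\dd s,\qquad
\cE_b=2|R_b|+\one_{B_b}\big(|U[\phi_b]|+2|Y_b|\big).
\]
We have $\|U[\phi_b]\|_2\le Cb^{d/2-a}\le Cb^{-1/2}$ and $\|Y_b\|_2\le C$. If $\eta m\ge2$, Cauchy--Schwarz gives $\E\cE_b\le C(N^{-\delta}+b^{\eta m/4})$. Sum over the $O(\log N)$ resolved scales and take $\eps$ small.
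\end{proof}

\subsection{The density ratio}

Let $\cG_h$ be the set of initial points whose solution of \eqref{New} exists on $[0,T]$ and satisfies $\sup_{t\le T}|W_t|\le h$.

\begin{thm}[Existence and density bound]\label{thm:ratio}
Assume \eqref{Pot} with $a<a_d$, and \eqref{Reg}. There are $C>0$ and $c\in(0,1)$ such that
\[
P_0(\cG_h)\ge1-Ce^{-ch}\qquad\text{for }0\le h\le c\log N .
\]
\end{thm}

\begin{proof}
\textbf{(i) No collisions while $W$ is bounded.} Fix $T_0\le T$. Let $\theta$ be the supremum of all $t\le T_0$ such that the solution exists on $[0,t]$ with $|W|\le h$ there. By \eqref{eq:liouville},
\begin{equation}\label{eq:stop}
\E_0\int_0^\theta\cE(s,Z_s)\dd s\le e^{2h}\int_0^{T_0}\E_s\cE\dd s\qquad\text{for all }\cE\ge0 .
\end{equation}
In particular $\int_0^\theta|x_i-x_j|^{-a}\dd s<\infty$ almost surely for all $i\ne j$. The velocities then stay bounded, and $Z_s$ converges as $s\uparrow\theta$. A collision at time $\theta$ would force $|x_i-x_j|$ to be $O(\theta-s)$, which is impossible because $a>1$. So almost surely the solution extends beyond $\theta$, and $\theta<T_0$ implies $|W_\theta|=h$.

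\medskip
\noindent\textbf{(ii) Short times.} Let $1/\eps\le h\le(\eps/3)\log N$, and apply Proposition~\ref{prop:short} with $m=h$. Fix $r$, independently of $h$ and $N$, so small that $Cr^\eps\le1/4$ and $r^\eps\le e^{-3}$. Then $\E\cE\le Ce^{-3h}$.

For this $r$, Lemma~\ref{lem:U}(ii) shows that $V=|U[\phi^{>r}]|$ satisfies $\|V\|_h\le C_1h$ and $\|V\|_2\le C$. Hence $\cE'=V\one_{\{V>e^6C_1h\}}$ has $\E\cE'\le Ce^{-3h}$. Choose $T_0$ with $e^6C_1T_0\le1/4$. Then
\[
|W_\theta|\le\frac h2+\int_0^\theta(\cE+\cE')\dd s .
\]
Markov's inequality and \eqref{eq:stop} give $P_0(\theta<T_0)\le Ce^{-h}$. After enlarging $C$, this also holds for $h<1/\eps$.

\medskip
\noindent\textbf{(iii) Iteration.} Let $\pi_k(h)$ be the probability that the solution fails to exist, or $|W|$ exceeds $h$, during $[0,kT_0]\cap[0,T]$. Step (ii) applies with the same constants if we start from the product measure at time $kT_0$. Using it at level $3h$, together with \eqref{eq:liouville}, we obtain
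\[
\pi_{k+1}(4h)\le\pi_k(h)+e^{2h}\cdot Ce^{-3h}\qquad\text{for }h\le(\eps/9)\log N .
\]
Finitely many steps give the claim.
\end{proof}

\noindent The theorem does not extend to $a=(d+1)/2$, which for $d=3$ is the Coulomb case.

\begin{prop}[Failure at the endpoint]\label{prop:sharp}
Let $d\ge3$, $a=(d+1)/2$ and $K(x)=\pm x|x|^{-a-1}$, and assume \eqref{Reg}. Put $\Delta(t,z_1,z_2)=\nabla_v\log f(t,z_1)-\nabla_v\log f(t,z_2)$. Suppose that $\Delta(0,z_1,z_2)$ is not parallel to $v_1-v_2$ for some pair with $x_1=x_2$. Then $P_0(\cG_h)\to0$ as $N\to\infty$, for every fixed $h$.
\end{prop}

\begin{proof}
Suppose that $P_0(\cG_h)$ stays bounded below along a subsequence. Fix $0<t\le\min\{1,T\}$ with $Lt\le1/8$. For a symmetric $\psi\in C_c^1(\R^{4d})$ let $g(s)=\psi\circ\varphi_{t,s}$, so that $\cD g=0$. Integrate \eqref{eq:gen} along trajectories and then over $\cG_h$. By \eqref{eq:liouville} and the $L^2$ bound on $\cK$,
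\[
\Big|\int_0^tc[g]\dd s\Big|\le C'\|\psi\|_2+C'\sup_{s\le t}\|R[g]\|_1 ,
\]
with $C'$ independent of $\psi$ and $N$.

The last term tends to zero. For $R_2$ this was shown in Lemma~\ref{lem:gen}. In $R_3$, split $K$ at $|x|=r=N^{-3/4}$. The outer part is $O(N^{-1/2}r^{-1/2})$ by Lemma~\ref{lem:U}(i) with $p=2$. The inner part is $O(N^{1/2}r^{d-a})$, by orthogonality in the index $j$ and the triangle inequality in $i$ and $k$.

Put $\Phi=K(x_1-x_2)\cdot\Delta$ and $G=\int_0^t\Phi(s)\circ\varphi_{s,t}\dd s$. An integration by parts gives $c[g]=-\frac N{N-1}\E[\Phi\,\Pi g]$. Hence $|\E_t[\psi\,\Pi G]|\le C'\|\psi\|_2$ for all such $\psi$. So $\Pi G\in L^2$, and $G\in L^2$ because $G-\Pi G$ is polynomially bounded.

Now consider pairs that pass each other at a time $s_0\in(0,t)$, with relative velocity $u$ and small relative position $\mathbf b\perp u$. Let $(s_0,z_2(s_0),u)$ range over a small compact neighbourhood on which $u\neq0$ and $\Delta$, evaluated at $\mathbf b=0$, is not parallel to $u$. It exists by continuity. Near the passage, $\frac{\mathrm d}{\mathrm ds}(y\cdot u)=|u|^2+O(|y|^2)$, with $y,u$ as in \eqref{eq:straight}. So these parameters and $\mathbf b$ are coordinates, in which Lebesgue measure has density $|u|+o(1)$ as $\mathbf b\to0$. By \eqref{eq:straight}, $|y(s)|\ge\frac12(|\mathbf b|+|s-s_0||u|)$. Rescaling $s-s_0$ by $|\mathbf b|$ and using dominated convergence, we get
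\[
G=|\mathbf b|^{1-a}\Big(\pm\frac{\mathbf b\cdot\Delta}{|\mathbf b|\,|u|}\int_\R\frac{\mathrm ds}{(1+s^2)^{(a+1)/2}}+o(1)\Big).
\]
Since $|\mathbf b|^{2-2a}=|\mathbf b|^{1-d}$ is not integrable at the origin of $\R^{d-1}$, this contradicts $G\in L^2$.
\end{proof}

\section{Mean field limit}\label{sec:mf}

In this section $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\R^{2dN})$ with Lebesgue measure.

\begin{defn}[Counting functional {\cite{Pickl,NP}}]
Let $p_i$ be the orthogonal projection onto $\alpha(t)$ in the variable $z_i$. Put $q_i=1-p_i$ and $\cN=\sum_iq_i$. For $0\le\lambda\le1$ define
\[
\beta_N^\lambda(t)=\big\langle\alpha_N(t),\,\min\{\cN/N^\lambda,1\}\,\alpha_N(t)\big\rangle .
\]
\end{defn}

\noindent In \cite{NP} this quantity is written after a Fourier transform in $v$, which is unitary and does not change it. By symmetry, $\beta_N^1=\|q_1\alpha_N\|^2$.

We begin with regular potentials. As in the quantum setting \cite{KP,MPP}, we control $q_1\alpha_N$ together with its gradient.

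\begin{thm}[Rate for regular potentials]\label{thm:reg}
Let $\Gamma\in C^3(\R^d)$ be even, with bounded derivatives of orders one to three. Let $\alpha(0)\in H^2$ and $\alpha_N(0)\in H^2$ be normalized, with $\alpha_N(0)$ symmetric. Then $Q=\|q_1\alpha_N\|+\|\nabla_{z_1}q_1\alpha_N\|$ satisfies
\[
Q(t)\le C\big(Q(0)+N^{-1/2}\big)\qquad(0\le t\le T),
\]
where $C$ depends only on $d$, $T$, $\Gamma$ and $\|\alpha(0)\|_{H^2}$. For $\alpha_N(0)=\alpha(0)^{\otimes N}$ it follows that $\beta_N^\lambda(t)\le CN^{-\lambda}$ for all $0\le\lambda\le1$.
\end{thm}

\begin{proof}
By \cite[Thms.~3.1, 3.5, Cor.~3.8]{NP}, both solutions are global and depend continuously on the data in $L^2$, and $\|\alpha(t)\|_{H^2}\le C$. By approximation we may take smooth, compactly supported data. Write $\|\cdot\|_*$ for the norm of $H^1$ in $z_1$ and $L^2$ in the other variables.

Equation \eqref{HVl} says $\partial_t\alpha=-\Lambda\alpha$, with the antisymmetric operator $\Lambda=v\cdot\nabla_x+E\cdot\nabla_v-K*J$. Hence $\partial_tq_1=-[\Lambda_1,q_1]$. The terms of $\cL-\partial_t$ that involve $z_1$ are $\Lambda_1+B$, where
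\[
B=\frac1{N-1}\sum_{k\ge2}B_k,\qquad B_k=K(x_1-x_k)\cdot(\nabla_{v_1}-\nabla_{v_k})-E(x_1)\cdot\nabla_{v_1}+(K*J)(x_1).
\]
It follows that
\[
\cL(q_1\alpha_N)=p_1Bq_1\alpha_N-q_1Bp_1\alpha_N=:S .
\]
For $k\ge2$, inserting $p_k+q_k$ and using symmetry gives $\|\nabla_{z_k}q_1\alpha_N\|\le CQ$. Consequently $\|[\cL,\nabla_{z_1}]q_1\alpha_N\|\le CQ$ and $\|p_1Bq_1\alpha_N\|_*\le CQ$.

By the definition of $E$ and $J$ we have $p_kB_kp_k=0$. Thus
\[
B_kp_1=B_kq_kp_1+T_k,\qquad T_k=q_kB_kp_kp_1 .
\]
As $\alpha\in H^2$, we have $\|B_kq_kp_1\alpha_N\|_*\le CQ$ and $\|T_k\psi\|_*\le C\|\psi\|$ for all $\psi$. For $k\ne l$, the projection $q_l$ commutes with $T_k$, so
\[
|\langle T_k\alpha_N,T_l\alpha_N\rangle_*|=|\langle T_kq_l\alpha_N,T_lq_k\alpha_N\rangle_*|\le CQ^2 .
\]
Since $q_1$ is bounded for $\|\cdot\|_*$, we conclude that $\|S\|_*\le C(Q+N^{-1/2})$. The Newtonian flow preserves the $L^2$ norm, so Duhamel's formula and Gronwall's lemma give the bound on $Q$. Finally, $\beta_N^\lambda\le N^{1-\lambda}Q^2$.
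\end{proof}

\begin{rmk}
For $\lambda>0$, a bound $\beta_N^\lambda=o(N^{-\lambda})$ would imply $\||\alpha_N|^2-f^{\otimes N}\|_{L^1}\to0$. The empirical measure would then fluctuate like that of independent particles. Its fluctuations are instead governed by the linearized Vlasov equation \cite{BH}, so the rate cannot be improved in general.
\end{rmk}

\noindent We now come to the main result.

\begin{thm}[Mean field limit for singular forces]\label{thm:main}
Let $d\ge2$ and assume \eqref{Pot} with $a<a_d$. Let $\alpha$ be a normalized solution of \eqref{HVl} on $[0,T]$ satisfying \eqref{Reg}, and let $\alpha_N(0)=\alpha(0)^{\otimes N}$. There are $C,\gamma>0$, depending only on $d,a,T,C_\Gamma,C_0$, such that for all $N\ge3$, $0\le t\le T$ and $0\le\lambda\le1$,
\[
\beta_N^\lambda(t)\le CN^{-\gamma\lambda},\qquad 1-\|\alpha_N(t)\|^2\le CN^{-\gamma}.
\]
\end{thm}

\begin{rmk}
The exponent $\gamma$ we obtain is small and decreases with $T$. The gap between $a_d$ and $(d+1)/2$ for $d\le5$ comes from steps (iv) and (v) in the proof of Lemma~\ref{lem:corr}. The corrector follows mean field characteristics, so it is useful only while the true trajectories deviate from them by less than $b$. We do not know how to close this gap. Proposition~\ref{pr\string op:sharp} concerns only the density ratio, and does not exclude a mean field limit for the Coulomb force in three dimensions.
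\end{rmk}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The bound on the mass is Theorem~\ref{thm:ratio} with $h=c\log N$. Put $M=N^\lambda$. We may assume that $M$ is large, since $\beta_N^\lambda\le1$, and that $a>d/2$. A dyadic $r\le\eps$ and levels $h_1\le h_2\le c\log N$ will be chosen at the end.

\medskip
\noindent\textbf{(i) Long range part.} Let $g$ solve
\[
\cD g+\cK g=\phi^{>r},\qquad g(0)=0 .
\]
We work with $C^1$ kernels in the norm $\sup(|g|+|\nabla g|)/\omega$, for a fixed and sufficiently large weight. Composition with the mean field flow is bounded in this norm. So is $\cK$, because the substitution $x_*=x_1+y$ moves the $x_1$-derivative from $K$ onto $g\nabla_vf$. Iterating Duhamel's formula gives a symmetric solution with
\[
|g|+|\nabla g|\le r^{-a-1}\omega .
\]
Put $G=U[g(t)]-\int_0^tc[g]\dd s$. By \eqref{eq:gen}, every solution of \eqref{New} on $[0,t]$ satisfies
\[
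W_t-G(Z_t)=\int_0^t\big(U[\phi^{<r}]-R[g]\big)(s,Z_s)\dd s .
\]
Since $3a<2d$, we can take $p>3/2$ in \eqref{eq:R}. After decreasing $\eps$, this gives $\|R[g]\|_1\le CN^{-\eps}r^{-a-1}$.

\medskip
\noindent\textbf{(ii) Backward estimate.} Regard $W_t$ as a function of the endpoint $Z_t$. Let $\Omega$ be the set of endpoints whose solution exists on $[0,t]$ and has $|W_s-W_t|\le h_2$ there. The reversed function $\alpha(t-s,x,-v)$ again satisfies \eqref{HVl} and \eqref{Reg}, and its version of $W$ is $W_{t-s}-W_t$. Theorem~\ref{thm:ratio} therefore gives
\[
P_t(\Omega^c)\le Ce^{-ch_2}.
\]
Proposition~\ref{prop:short} with $m=1/\eps$, and the reversed form of \eqref{eq:liouville}, give
\[
\E_t\big[\one_\Omega\,|W_t-G|\big]\le Ce^{2h_2}\big(r^\eps+N^{-\eps}r^{-a-1}\big).
\]

\noindent\textbf{(iii) Norm approximation.} The function
\[
\Psi(\zeta)=\exp\big(\min\{-\operatorname{Re}\zeta,h_1\}-i\operatorname{Im}\zeta\big)
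\]
is bounded by $e^{h_1}$ and Lipschitz with constant $e^{h_1}$. Define
\[
\hat\alpha_N=e^{i\vartheta_N(t)}\Psi(W_t)\,\alpha(t)^{\otimes N},\qquad
\tilde\alpha_N=e^{i\vartheta_N(t)}\Psi(G)\,\alpha(t)^{\otimes N},
\]
with $\hat\alpha_N=0$ where $W_t$ is undefined. By \eqref{eq:ratio}, $|\alpha_N-\hat\alpha_N|\le|\alpha_N|\one_{\{|W_t|>h_1\}}$. Hence Theorem~\ref{thm:ratio} gives $\|\alpha_N-\hat\alpha_N\|^2\le Ce^{-ch_1}$. Moreover,
\[
\|\hat\alpha_N-\tilde\alpha_N\|^2\le4e^{2h_1}\Big(P_t(\Omega^c)+\E_t\big[\one_\Omega\,|W_t-G|\big]\Big).
\]

\noindent\textbf{(iv) Counting.} For any $X\in L^2(P_t)$ we have $q_i(X\alpha^{\otimes N})=(X-\E^iX)\alpha^{\otimes N}$. Let $G^{(i)}$ be $G$ with $z_i$ replaced by an independent copy. Then
\begin{align*}
\langle\tilde\alpha_N,\cN\tilde\alpha_N\rangle
&=\frac12\sum_i\E\big|\Psi(G)-\Psi(G^{(i)})\big|^2
\le e^{2h_1}\sum_i\E\big|G-\E^iG\big|^2\\
&=2e^{2h_1}\|U[g(t)]\|_2^2\le Ce^{2h_1}r^{-2a-2}.
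\end{align*}
The last equality holds because $U[g(t)]$ is an orthogonal sum of centered functions of two particles. Since $\min\{\cN/M,1\}$ is bounded both by $1$ and by $\cN/M$,
\begin{align*}
\beta_N^\lambda&\le2\|\alpha_N-\tilde\alpha_N\|^2+\frac2M\langle\tilde\alpha_N,\cN\tilde\alpha_N\rangle\\
&\le Ce^{-ch_1}+Ce^{2h_1}\Big(e^{-ch_2}+e^{2h_2}\big(r^\eps+N^{-\eps}r^{-a-1}\big)+M^{-1}r^{-2a-2}\Big).
\end{align*}
Take $r$ within a factor $2$ of $M^{-\xi}$, with $\xi>0$ so small that $N^{-\eps}r^{-a-1}+M^{-1}r^{-2a-2}\le Cr^\eps$. Put $h_2=\frac\eps4\log(1/r)$ and $h_1=ch_2/4$. For small $\xi$ we have $h_2\le c\log N$. Every term above is then bounded by a fixed negative power of $M$.
\end{proof}

\begin{cor}[Propagation of chaos in total variation]
Under the assumptions of Theorem~\ref{thm:main}, let $\Sigma_{N,k}$ be the $k$ particle reduced density matrix of $\alpha_N(t)$, and let $f_{N,k}$ be the $k$-th marginal of $|\alpha_N(t)|^2$. For all $1\le k\le N$ and $0\le t\le T$,
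\[
\big\|f_{N,k}-f(t)^{\otimes k}\big\|_{L^1}\le\operatorname{Tr}\Big|\Sigma_{N,k}-\big|\alpha(t)^{\otimes k}\big\rangle\big\langle\alpha(t)^{\otimes k}\big|\Big|\le C\Big(\frac kN\Big)^{\gamma/2}.
\]
\end{cor}

\begin{proof}
The first inequality follows by testing with multiplication operators. Let $\psi=p_1\cdots p_k\alpha_N$ and choose $\lambda$ with $N^\lambda=N/k$. The operator $1-p_1\cdots p_k$ commutes with $\cN$ and is bounded both by $1$ and by $q_1+\dots+q_k$. Using the symmetry of $\alpha_N$ on each eigenspace of $\cN$, we get $\|\alpha_N-\psi\|^2\le\beta_N^\lambda$.

The operators $|\alpha_N\rangle\langle\alpha_N|$ and $|\psi\rangle\langle\psi|$ differ by at most $2\|\alpha_N-\psi\|$ in trace norm, and so do their partial traces. The partial trace of the second is $\|\psi\|^2|\alpha^{\otimes k}\rangle\langle\alpha^{\otimes k}|$, and $1-\|\psi\|^2\le1-\|\alpha_N\|^2+\beta_N^\lambda$. Theorem~\ref{thm:main} gives the claim.
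\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{BH} W.~Braun and K.~Hepp. The Vlasov dynamics and its fluctuations in the $1/N$ limit of interacting classical particles. \emph{Comm. Math. Phys.} 56, 1977.
\bibitem{BDJ} D.~Bresch, M.~Duerinckx, and P.-E.~Jabin. A duality method for mean-field limits with singular interactions. arXiv:2402.04695.
\bibitem{dlPG} V.~H.~de la Pe\~na and E.~Gin\'e. \emph{Decoupling: From Dependence to Independence}. Springer, 1999.
\bibitem{Dob} R.~L.~Dobrushin. Vlasov equations. \emph{Funct. Anal. Appl.} 13, 1979.
\bibitem{DJ} M.~Duerinckx and P.-E.~Jabin. A duality method for mean-field limits with singular interactions: The 2D Vlasov--Poisson equation and fluctuations. arXiv:2608.04104.
\bibitem{FP} M.~Feistl-Held and P.~Pickl. On the mean-field limit for the Vlasov--Poisson system. arXiv:2504.01471.
\bibitem{FKS} J.~Fr\"ohlich, A.~Knowles, and S.~Schwarz. On the mean-field limit of bosons with Coulomb two-body interaction. \emph{Comm. Math. Phys.} 288, 2009.
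\bibitem{GLZ} E.~Gin\'e, R.~Lata{\l}a, and J.~Zinn. Exponential and moment inequalities for $U$-statistics. In \emph{High Dimensional Probability II}. Birkh\"auser, 2000.
\bibitem{HJ} M.~Hauray and P.-E.~Jabin. Particle approximation of Vlasov equations with singular forces: propagation of chaos. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 48, 2015.
\bibitem{JW} P.-E.~Jabin and Z.~Wang. Mean field limit and propagation of chaos for Vlasov systems with bounded forces. \emph{J. Funct. Anal.} 271, 2016.
\bibitem{KJ} N.~Khoury and P.-E.~Jabin. Quantitative estimates for mean-field limits and correlation functions through a duality framework. arXiv:2605.02058.
\bibitem{KP} A.~Knowles and P.~Pickl. Mean-field dynamics: singular potentials and rate of convergence. \emph{Comm. Math. Phys.} 298, 2010.
\bibitem{LP} D.~Lazarovici and P.~Pickl. A mean field limit for the Vlasov--Poisson system. \emph{Arch. Ration. Mech. Anal.} 225, 2017.
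\bibitem{LNS} M.~Lewin, P.~T.~Nam, and B.~Schlein. Fluctuations around Hartree states in the mean-field regime. \emph{Amer. J. Math.} 137, 2015.
\bibitem{MPP} D.~Mitrouskas, S.~Petrat, and P.~Pickl. Bogoliubov corrections and trace norm convergence for the Hartree dynamics. \emph{Rev. Math. Phys.} 31, 2019.
\bibitem{NN} P.~T.~Nam and T.~T.~Nguyen. Propagation of chaos with singular potentials: A weighted duality approach. arXiv:2611.25687.
\bibitem{Neiss} R.~A.~Neiss. Generalized symplectization of Vlasov dynamics and application to the Vlasov--Poisson system. \emph{Arch. Ration. Mech. Anal.} 231, 2019.
\bibitem{NP} R.~A.~Neiss and P.~Pickl. A mean field limit for the Hamiltonian Vlasov system. arXiv:1811.12011.
\bibitem{Pickl} P.~Pickl. A simple derivation of mean field limits for quantum systems. \emph{Lett. Math. Phys.} 97, 2011.
\bibitem{Szn} A.-S.~Sznitman. Nonlinear reflecting diffusion process, and the propagation of chaos and fluctuations associated. \emph{J. Funct. Anal.} 56, 1984.
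\bibitem{UO} S.~Ukai and T.~Okabe. On classical solutions in the large in time of two-dimensional Vlasov's equation. \emph{Osaka J. Math.} 15, 1978.
\end{thebibliography}

\end{document}
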